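\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Ult}{\operatorname{Ult}}
\newcommand{\cp}{\operatorname{cp}}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Iterability for long extenders and the extent of the unique branch hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
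We prove in ZFC that the unique branch hypothesis (UBH) holds for strictly normal trees on $V$ (see Definition \ref{normal}), and that every such tree of limit length below the least measurable cardinal has a cofinal wellfounded branch. The extenders may be long, and there is no smallness assumption on $V$. We also prove UBH for all plus two trees of length $\omega$ with countably closed extenders. In the other direction, from an extendible cardinal we build a non-overlapping counterexample to UBH whose extenders are all $2^{\aleph_0}$-closed in their own models. This gives a negative answer to a problem stated by Sargsyan and Trang.
\end{abstract}

The \textit{Unique Branch Hypothesis} (UBH) says that no iteration tree on $V$ has two cofinal wellfounded branches. In this paper we prove it, together with the existence of branches, for a class of trees that admits long extenders, including those that witness supercompactness and hugeness. The class is given in Definition \ref{normal}. In outline, a tree is \textit{strictly normal} if it is normal, each extender has inaccessible length equal to its strength, and the rules of normality at a limit stage take account of all the generators accumulated along the branch.

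\begin{theorem}[Main Theorem]\label{main} Let $\T$ be a strictly normal iteration tree on $V$, with short or long extenders.
\begin{enumerate}
\item If $\T$ has limit length, then it has at most one cofinal wellfounded branch.
\item If $\T$ has successor length, then every strictly normal extension of $\T$ by one extender has a wellfounded last model.
\item If $\lh(\T)$ is a limit ordinal below the least measurable cardinal, then $\T$ has a cofinal wellfounded branch.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor} Every transitive model of ZFC that embeds elementarily into some $V_\Theta$ is $(\omega_1+1)$-iterable for strictly normal trees.
\end{corollary}

Martin and Steel formulated UBH in \cite{IT}. For countable trees with sufficiently closed short extenders they found a \emph{maximal} wellfounded branch, and they left open whether a cofinal one exists. Andretta and Steel \cite{AS} and Neeman \cite{Nee} obtained partial results. Woodin \cite{SEM} studied the corresponding hypotheses for long extenders. Counterexamples to unrestricted UBH were found by Woodin (see \cite{SEM}) and, from weaker assumptions, by Neeman and Steel \cite{NS}. Steel \cite{St02} and Sargsyan and Trang \cite{ST,ST2} approached UBH by showing that its failures have high consistency strength. The interest in these questions comes from the fact that iterability of $V$ is inherited by fully backgrounded extender models, as in \cite{FSIT}.

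The counterexamples just mentioned left open the problem singled out in \cite{ST}: does UBH hold for non-overlapping trees, or at least for tame ones, if each extender is $2^{\aleph_0}$-closed in the model it comes from? At length $\omega$, countable closure is enough and the shape of the tree is irrelevant.

\begin{theorem}\label{omega} Let $\T$ be a plus two iteration tree of length $\omega$ on $V$, with short or long extenders. Suppose each $M_n$ satisfies that $\Ult(V,E_n)$ is closed under $\omega$-sequences. Then $\T$ has at most one cofinal wellfounded branch.
\end{theorem}

At the next limit length the answer is negative.

\begin{theorem}\label{counter} Suppose $\mu$ is extendible and $\gamma<\mu$. There is a normal, non-overlapping tree $\T$ on $V$ of length $\omega\cdot2$ with two cofinal wellfounded branches, such that each $E_\alpha$ is short, has critical point above $\gamma$, and in $M_\alpha$ has inaccessible length equal to its strength. Consequently, in $V_\mu$ there is a proper class of strong cardinals and UBH fails for a tame tree with $2^{\aleph_0}$-closed extenders.
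\end{theorem}

This tree violates strict normality at exactly one place: the inequality $\nu_\omega<\lambda_\omega$ of Definition \ref{normal} becomes an equality. So that inequality cannot be weakened in the Main Theorem.

The idea of the uniqueness proofs is as follows. Suppose $b\neq c$ and $c$ is wellfounded. A model on $b$ contains small hulls of the earlier models. It can run the rest of the tree on these hulls and compute the height of the resulting model along $c$. If the hulls are suitably universal, these heights descend along $b$. Section 2 carries this out at length $\omega$. In longer trees the models are no longer countably closed, so in Section 3 we present the tree as an $\omega$-sequence of simultaneous ultrapowers of countably closed models. The Main Theorem is proved in Section 4 and Theorem \ref{counter} in Section 5. We do not treat stacks of trees. Nor do we treat comparison, which for long extenders is a separate problem.

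\section{Preliminaries}

We assume familiarity with \cite{IT}. We use a flat pairing function, so every infinite $V_\sigma$ is closed under pairs. Models satisfy at least $\mathrm{ZFC}^-$, and $V_\eta$ is computed in the model under discussion. In an iteration tree $\T$, the $T$-predecessor of $\alpha+1$ is $\alpha^*$, so that $M_{\alpha+1}=\Ult(M_{\alpha^*},E_\alpha)$. The iteration maps are $j_{\beta,\alpha}$.

\subsection{Extenders}

An extender $E\in M$ has a \textit{space} $\sigma=\sigma(E)$ and a transitive set of \textit{seeds} $S(E)\subseteq j_E(V_\sigma)$, closed under pairs. It is the function $A\mapsto j_E(A)\cap S(E)$ on $V^M_{\sigma+1}$. It is \textit{short} if $\sigma=\cp(E)$ and \textit{long} otherwise. It can be applied to any $N$ with $V^N_\sigma=V^M_\sigma$ and $V^N_{\sigma+1}\subseteq M$. The elements of $\Ult(N,E)$ are the $j_E(f)(a)$, where $f\in N$ has domain $V_\sigma$ and $a\in S(E)$. If $V_\rho^M\subseteq S(E)$, then $\Ult(N,E)$ and $M$ have the same $V_\rho$.

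Suppose $p:M\to M'$ and $q:N\to N'$ are elementary, they agree on $V^N_{\sigma+1}$, and $p(E)$ can be applied to $N'$. The shift lemma says that
\[ j_E(f)(a)\mapsto j_{p(E)}(q(f))(p(a)) \]
is an elementary embedding of $\Ult(N,E)$ into $\Ult(N',p(E))$. We call it the \textit{shift map}. It agrees with $p$ on $S(E)$, and it commutes with $q$ and the ultrapower maps.

Borrowing a term from \cite{SEM}, we say that $E$ is \textit{strongly closed} in $M$ if $S(E)=V^M_\lambda$ for an $M$-inaccessible $\lambda=\lambda(E)$, called its \textit{length}, and $\sigma(E)$ is least with $j_E(\sigma(E))\geq\lambda$. If in this case $M$ and $N$ have the same $V_{\sigma+1}$, then the shift map also agrees with $p$ at $\lambda$.

\begin{lemma}\label{closed} Suppose $E$ is strongly closed, with space $\sigma$ and length $\lambda$. Then $j_E$ moves every ordinal in $[\cp(E),\lambda)$. Moreover $\sigma$ is a limit ordinal below $\lambda$, and $j_E\rest V_\sigma\in V_\lambda$.
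\end{lemma}
\begin{proof} A fixed point $\eta\in[\cp(E),\lambda)$ would give a nontrivial elementary embedding of $V_{\eta+2}$ into itself, contrary to Kunen's theorem. So the critical sequence leaves $\lambda$, and $\sigma<\lambda$. By minimality $\sigma$ is a limit ordinal and $j_E[V_\sigma]\subseteq V_\lambda$. The last claim follows because $\lambda$ is inaccessible.
\end{proof}

The ultrapower by a strongly closed extender is closed under sequences of length $\cp(E)$, since $V_\lambda$ is. In particular such an extender is $2^{\aleph_0}$-closed.

\subsection{Iteration trees}

We write $\sigma_\alpha=\sigma(E_\alpha)$ and $\lambda_\alpha=\lambda(E_\alpha)$.

\begin{definition}[Strictly normal tree]\label{normal} A tree $\T$ is \emph{normal} if each $E_\alpha$ is strongly closed in $M_\alpha$, the $\lambda_\alpha$ are strictly increasing, and $\alpha^*$ is the least $\beta$ with $\sigma_\alpha<\lambda_\beta$. For such a tree let
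\[ \nu_0=0,\qquad \nu_{\xi+1}=\lambda_\xi,\qquad \nu_\alpha=\sup_{\beta<_T\alpha}\,\sup j_{\beta,\alpha}[\nu_\beta]\ \text{ for limit }\alpha. \]
We say $\T$ is \emph{strictly normal} if also $\nu_\alpha<\lambda_\alpha$ and $\nu_{\alpha^*}\leq\sigma_\alpha$ whenever $\alpha+1<\lh(\T)$.
\end{definition}

The two inequalities are restrictions only when $\alpha$, respectively $\alpha^*$, is a limit ordinal. Suppose the extenders are short. Then a normal tree is non-overlapping, $\nu_\alpha=\sup_{\xi<\alpha}\lambda_\xi$, and the second inequality is automatic. So is the first, if no $\lambda_\alpha$ is a limit of inaccessibles in $M_\alpha$.

In a strictly normal tree $j_{\xi^*,\xi+1}[\nu_{\xi^*}]\subseteq\lambda_\xi$, by the minimality of $\sigma_\xi$. Hence
\begin{equation}\label{nu} j_{\beta,\alpha}[\nu_\beta]\subseteq\nu_\alpha\quad\text{whenever }\beta\leq_T\alpha. \end{equation}

\begin{lemma}\label{crit} Suppose $\T$ is normal, $\alpha<\lh(\T)$ is a limit ordinal, $\beta<\alpha$ and $\eta<\lambda_\beta$. Then $\cp(j_{\gamma,\alpha})>\eta$ for all sufficiently large $\gamma<_T\alpha$.
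\end{lemma}
\begin{proof} Suppose $\xi+1<_T\alpha$, $\xi^*>\beta$ and $\cp(E_\xi)\leq\eta$. Then $\eta<\sigma_\xi$, so $j_{\xi^*,\xi+1}(\eta)>\eta$ by Lemma \ref{closed}. If there were infinitely many such $\xi$, the ordinals $j_{\gamma,\alpha}(\eta)$ would descend infinitely often.
\end{proof}

As usual, it follows that $M_\beta$ and $M_\alpha$ have the same $V_{\lambda_\beta}$ for $\beta\leq\alpha$.

For an arbitrary tree of length $\omega$, put $\mu_n=\sup(\{\omega\}\cup\{\sigma_m:m^*\leq n<m\})$. The tree is \textit{plus two} if $V^{M_n}_{\mu_n+2}\subseteq S(E_n)$ for all $n$.

\subsection{Universal hulls}

Given a tree $\T$, we fix $\Omega=\beth_\Omega$ of cofinality $\omega$ with all extenders of $\T$ in $V_\Omega$. For an ordinal $r$ let
\[ H_r=H\big((\beth_{\Omega+\omega\cdot r+1})^+\big). \]
Then $V_\Omega\in H_r\in H_{r'}$ for $r<r'$, and ${}^yx\in H_r$ whenever $x\in H_r$ and $y\in V_\Omega$. So if $E\in V_\Omega$, then $j_E(\Omega)=\Omega$, and $\Ult(H_r,E)=j_E(H_r)$ is a definable class of $H_r$.

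Let $A\subseteq H_r$ be infinite, with $|A|<\Omega$. An elementary $\tau:N\to H_r$, with $N$ transitive, is \textit{universal over $A$} if
\begin{enumerate}
\item $A\subseteq\ran\tau$, $|N|\leq2^{|A|}$, and $N$ is closed under $|A|$-sequences;
\item every $Y\prec H_r$ with $A\subseteq Y$ and $|Y|=|A|$ has an elementary embedding into $\ran\tau$ that fixes $A$ pointwise.
\end{enumerate}
Such a $\tau$ exists, since the $Y$ in clause 2 have at most $2^{|A|}$ isomorphism types over $A$.

An elementary embedding $q:N\to N'$ is \textit{bounded} if $\ran q$ is contained in a transitive element of $N'$. This holds if $q\in N'$. If $q$ is bounded, then any shift map obtained from $q$ is bounded by the image of the same set.

\section{Trees of length $\omega$}

In this section we prove Theorem \ref{omega}. Let $\T$ be as in that theorem and let $b\neq c$ be cofinal branches with $c$ wellfounded. We show that $b$ is illfounded.

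By induction, each $M_n$ is closed under $\omega$-sequences. Indeed, a countable sequence of seeds of $E_n$ is coded in the $V_{j_{E_n}(\sigma_n)+1}$ of $\Ult(M_n,E_n)$, and $M_{n+1}$ has the same sets of that rank.

Let $H^n=j_{0,n}(H_0)$. Fix a countable elementary submodel of a large $V_\Theta$ containing $\T$, $c$ and $\Omega$. Bars denote images under its transitive collapse, and $\pi_n:\bar H^n\to H^n$ is the restriction of the uncollapse map. Note that $\pi_n\in H^n$.

An \textit{$n$-realization} is a sequence $\Psi=\la\psi_m:\bar H^m\to N_m\mid m\leq n\ra$ of elementary maps into transitive sets such that, for $m<n$,
\begin{center}
$\psi_m$ and $\psi_{m+1}$ agree on $V_{\bar\mu_m+1}$, and $V^{N_m}_{\psi_m(\bar\mu_m)+1}\subseteq N_{m+1}$.
\end{center}
The targets are part of the data. A \textit{morphism} $\tau:\Psi\to\Psi'$ is a sequence of elementary maps $\tau_m:N_m\to N'_m$ such that $\tau_m\circ\psi_m=\psi'_m$, and $\tau_m,\tau_{m+1}$ agree on $V^{N_m}_{\psi_m(\bar\mu_m)+1}$. A subscript minus means that the last term is deleted. Let $\Pi^n=\la\pi_m\mid m\leq n\ra$.

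The \textit{run} of $\Psi$ is obtained by copying the rest of $\bar\T$. That is, for $m\geq n$ we put $N_{m+1}=\Ult(N_{m^*},\psi_m(\bar E_m))$ and let $\psi_{m+1}$ be the shift map. Morphisms extend to runs by the shift lemma. The run of $\Pi^n$ is $\la\pi_m\mid m<\omega\ra$. All our realizations will have morphisms into some $\Pi^n$, so their runs are wellfounded, and so are the direct limits of their runs along $c$. Let $h(\Psi)$ be the ordinal height of that direct limit. It is computed from $\Psi$ and a hereditarily countable parameter by an absolute recursion. We record three facts.
\begin{enumerate}
\item[(R1)] For $m\geq n$, the models $N_m$ and $N_{m+1}$ of the run have the same $V_{\psi_m(\bar\mu_m)+2}$. The two corresponding components of an extended morphism agree on this set, since it consists of seeds.
\item[(R2)] If $\tau:\Psi\to\Psi'$ is a morphism and $\tau_\ell$ is bounded for $\ell=\max(c\cap(n+1))$, then $h(\Psi)<h(\Psi')$.
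\item[(R3)] Given finitely many elements of the models $H^m$, $m<\omega$, there are finite $y_m\subseteq H^m$, $m\leq n$, with the following property. If the ranges of a morphism into $\Pi^n$ contain the $y_m$, then the ranges of its extension contain the given elements. To see this, repeatedly replace $j_{m^*,m+1}(f)(a)$ by $f\in H^{m^*}$ and $a\in H^m$.
\end{enumerate}

Suppose $Y$ is an $n$-realization ending in $\pi_n$. Suppose $e:K\to H^n$ is elementary, with $K$ transitive and $V_{\mu_n}\cup\{\pi_n,Y_-\}\subseteq\ran e$. Then
\[ Y^e=e^{-1}(Y_-)\cat\la e^{-1}\circ\pi_n,\ \pi_{n+1}\ra \]
is an $(n+1)$-realization, and the restrictions of $e$ form a morphism $(Y^e)_-\to Y$. Here we use that $e$ fixes all subsets of $V_{\mu_n}$ in $K$.

We now define $n$-realizations $\Psi^n$ ending in $\pi_n$, with $\Psi^n_-\in H^n$. Let $\Psi^0=\Pi^0$. Given $\Psi^n$, work in $M_n$ and choose a map $\tau_n$ into $H^n$ that is universal over
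\[ A_n=V_{\mu_n}\cup\{\pi_n,\Psi^n_-\}. \]
Put $\Psi^{n+1}=(\Psi^n)^{\tau_n}$. In $M_n$, the set $\Psi^{n+1}_-$ has hereditary size at most $|V_{\mu_n+1}|$. So it is coded in $V_{\mu_n+2}$ and belongs to $H^{n+1}$. Composing restrictions of the $\tau_m$ gives a morphism $\Psi^n\to\Pi^n$. Note also that $\tau_n\in H^n$.

\begin{lemma}\label{univ} Let $y_m\subseteq H^m$ be finite for $m<n$. There are an $n$-realization $Y$ ending in $\pi_n$ and morphisms $\iota:Y\to\Pi^n$ and $\eps:Y\to\Psi^n$ such that $\iota_n$ and $\eps_n$ are the identity, $Y_-,\eps_-\in H^n$, and $y_m\subseteq\ran\iota_m$ for $m<n$.
\end{lemma}
\begin{proof} This is trivial for $n=0$. Suppose $Y,\iota,\eps$ work for $n$, and $y_n$ is given. In $M_n$, choose $e:K\to H^n$ with $|K|=|A_n|$ whose range includes $A_n\cup\{Y_-,\eps_-\}\cup y_n$ and each $\iota_m^{-1}[y_m]$. The new realization is $Y^e$. The new $\iota$ is $e$ followed by the old $\iota$, with the identity in the last place.

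By universality there is an elementary $e':K\to H^n$ in $M_n$ such that $\ran e'\subseteq\ran\tau_n$ and $g=e'\circ e^{-1}$ fixes $A_n$ pointwise. Then $g(\eps_-)\cat\la\mathrm{id}\ra$ is a morphism from $g(Y_-)\cat\la\pi_n\ra$ to $\Psi^n$. Composing it with $e'$, we get a morphism $(Y^e)_-\to\Psi^n$ whose values all lie in $\ran e'$. Follow this by $\tau_n^{-1}$ and add the identity in the last place. This is the new $\eps$. The new $Y_-$ and $\eps_-$ are coded in $V^{M_n}_{\mu_n+2}$, so they belong to $H^{n+1}$.
\end{proof}

The next lemma finishes the proof, because $b\cap c$ is finite.

\begin{lemma}\label{descent} Suppose $n<n'$ are in $b$, and $\ell=\max(c\cap(n'+1))$ satisfies $n<\ell<n'$. Then $h(\Psi^{n'})<j_{n,n'}(h(\Psi^n))$.
\end{lemma}
\begin{proof} By (R3) and Lemma \ref{univ}, choose $Y,\iota,\eps$ at stage $n$ so that, after extension to the runs, $\Psi^m_-,\pi_m,\tau_m\in\ran\iota_m$ for $n\leq m\leq n'$. Let $\la\rho_m:\bar H^m\to R_m\mid m<\omega\ra$ be the run of $\Psi^n$. Let $\varphi_m=\eps_m\circ\iota_m^{-1}$, a partial elementary map from $H^m$ to $R_m$. Then $\varphi_m(\pi_m)=\rho_m$ for $n\leq m\leq n'$. For these $m$ put
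\[ \Phi^m=\varphi_m(\Psi^m_-)\cat\la\rho_m\ra. \]
Thus $\Phi^n=\Psi^n$.

For $n\leq m<n'$, the set $\Psi^{m+1}_-$ is definable from $\Psi^m_-,\pi_m,\tau_m$ and is coded in $V_{\mu_m+2}$. So $\varphi_m(\Psi^{m+1}_-)=\varphi_{m+1}(\Psi^{m+1}_-)$ by (R1). By elementarity, the restrictions of $\varphi_m(\tau_m)$ form a morphism $\Phi^{m+1}_-\to\Phi^m$, and $\varphi_m(\tau_m)$ fixes subsets of $V_{\rho_m(\bar\mu_m)}$. Composing these maps, we obtain a morphism
\[ \Phi^{n'}\to\la\rho_m\mid m\leq n'\ra. \]
Its $\ell$th component factors through $\varphi_\ell(\tau_\ell)\in R_\ell$, so it is bounded.

Let $\Xi$ be $\iota_{n'}^{-1}(\Psi^{n'}_-)$ followed by the $n'$th term of the run of $Y$. The restrictions of $\eps_{n'}$ form a morphism $\Xi\to\Phi^{n'}$. Hence $h(\Xi)<h(\Psi^n)$ by (R2).

The last model of $\Xi$ is obtained from $H^n$ by finitely many ultrapowers. Apply the same extenders to all of $M_n$, obtaining $i:M_n\to M'$. Then the last model of $\Xi$ is $i(H^n)$. The shift lemma extends $\iota_{n'}$ to an elementary $\iota^+:M'\to M_{n'}$ with $\iota^+\circ i=j_{n,n'}$. We have $\iota^+(\Xi)=\Psi^{n'}$, and $h$ is absolute. Therefore
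\[ h(\Psi^{n'})=\iota^+(h(\Xi))<\iota^+\big(i(h(\Psi^n))\big)=j_{n,n'}(h(\Psi^n)).\qedhere \]
\end{proof}

\section{Finite approximations}

Throughout this section $\T$ is a strictly normal tree on $V$. Finite supports for iteration trees appear in \cite{Mit} and \cite{Sch}, and the commutation of ultrapowers in Lemma \ref{insert} is of the kind used in normalization \cite{St22}. We need versions for long extenders, so we give the proofs.

\subsection{Supports}

Let $s$ be a finite set of indices of extenders of $\T$. The \textit{nodes} of $s$ are $0$ and the $\zeta+1$ for $\zeta\in s$. Let $[\alpha]_s$ be the largest node that is $\leq_T\alpha$. We regard each $\zeta\in s$ as an \textit{edge} joining the nodes $[\zeta]_s$ and $\zeta+1$.

Indices $\alpha$ and $\beta$ are \textit{$\eta$-linked over $s$} if they are joined by a finite chain of indices $\leq\max(\alpha,\beta)$ in which each consecutive pair, in some order, has one of the following forms:
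\begin{enumerate}
\item[(a)] $\zeta,\zeta+1$, where $\zeta\in s$ and $\eta<\lambda_\zeta$;
\item[(b)] $\gamma,\gamma'$, where $\gamma<_T\gamma'$, $[\gamma]_s=[\gamma']_s$ and $\eta<\cp(j_{\gamma,\gamma'})$.
\end{enumerate}

We define by recursion the \textit{supports} $s$, together with elementary maps $k^s_\alpha:M^s_\alpha\to M_\alpha$. These are specified at nodes, and in general
\[ M^s_\alpha=M^s_{[\alpha]_s},\qquad k^s_\alpha=j_{[\alpha]_s,\alpha}\circ k^s_{[\alpha]_s}. \]
The empty set is a support, with $k^\emptyset_0$ the identity on $V$. If $s\subseteq\xi$ is a support, then $s\cup\{\xi\}$ is a support provided that
\begin{center}
$E_\xi,\nu_\xi\in\ran k^s_\xi$, and $\xi^*$ and $\xi$ are $\sigma_\xi$-linked over $s$.
\end{center}
Write $E^s_\xi,\lambda^s_\xi,\nu^s_\xi$ for the preimages of $E_\xi,\lambda_\xi,\nu_\xi$ under $k^s_\xi$. At the new node $\xi+1$ we place $\Ult(M^s_{\xi^*},E^s_\xi)$ and the shift map. The old nodes are unchanged.

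The shift lemma applies here because of the following observation. If $\alpha$ and $\beta$ are $\eta$-linked over $s$ and $\eta=k^s_\alpha(\eta')$, then $k^s_\alpha$ and $k^s_\beta$ have the same restriction to $V_{\eta'+\omega}$, and $\eta'<\lambda^s_\zeta$ for each edge $\zeta$ used in the chain. This is immediate for a pair of either form.

By induction on $|s|$, each $M^s_\alpha$ is closed under $2^{\aleph_0}$-sequences.

A support is \textit{connected} if $\zeta+1\leq_T\zeta'$ whenever $\zeta<\zeta'$ are consecutive elements of it. Its edges then form a path. Its nodes are the $[\zeta]_s$ for $\zeta\in s$, which are distinct, and the \textit{last node} $\max s+1$ (which is $0$ if $s=\emptyset$). For consecutive $\zeta<\zeta'$, formula \eqref{nu} gives $k^s_{\zeta'}[\lambda^s_\zeta]\subseteq\nu_{\zeta'}$. Hence
\begin{equation}\label{incr} \lambda^s_\zeta\leq\nu^s_{\zeta'}<\lambda^s_{\zeta'}. \end{equation}

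\begin{lemma}\label{supports}
\begin{enumerate}
\item The union of two supports is a support, and $\ran k^s_\alpha$ increases with $s$.
\item Each element of $M_\alpha$ lies in $\ran k^s_\alpha$ for some support $s\subseteq\alpha$. Each $\xi$ with $\xi+1<\lh(\T)$ belongs to a support contained in $\xi+1$.
\item Each support $s\subseteq\alpha$, where $\alpha<\lh(\T)$, is contained in a connected support $t\subseteq\alpha$ whose last node is $\leq_T\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof} For 1, let $u=s\cup t$. We show by induction on $\alpha$ that $u\cap\alpha$ is a support, that the range at $\alpha$ only grows when we pass from $s$ or $t$ to $u$, and that indices $\leq\alpha$ which are $\eta$-linked over $s$ or $t$ are $\eta$-linked over $u$. The only point to check is a pair $\gamma,\gamma'$ of form (b) for which $\gamma<_T\zeta+1\leq_T\gamma'$ for some $\zeta\in u$. For each such $\zeta$ we have $\eta<\cp(E_\zeta)\leq\sigma_\zeta$. So $\zeta^*$ is $\eta$-linked to $\zeta$ over $u$, and hence to $\zeta+1$. The remaining parts of the path from $\gamma$ to $\gamma'$ have form (b).

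We prove 2 by induction on $\alpha$, together with the following claim: if $\beta\leq\alpha$ and $\eta<\lambda_\beta$, then $\beta$ and $\alpha$ are $\eta$-linked over some support $s\subseteq\alpha$. Suppose $\alpha=\xi+1$. Since $\sigma_\xi<\lambda_{\xi^*}$, the set $s\cup\{\xi\}$ is a support for all sufficiently large supports $s\subseteq\xi$. It captures $j_{\xi^*,\alpha}(f)(a)$ once $s$ captures $f$ and $a$. It links $\beta\leq\xi$ to $\alpha$ once $s$ links $\beta$ to $\xi$. If $\alpha$ is a limit, use a support contained in a sufficiently large $\gamma<_T\alpha$, and Lemma \ref{crit}.

Clause 3 is another induction. If $\alpha=\xi+1$, enlarge $s$ to contain $\xi$, apply the induction hypothesis to $s\cap\xi$ and $\xi$, and add $\xi$ again. If $\alpha$ is a limit, apply the induction hypothesis to some $\gamma<_T\alpha$ with $s\subseteq\gamma$.
\end{proof}

If $s\subseteq t$ are supports, then so is each $s\cup(t\cap\xi)$. Thus one can pass from $s$ to $t$ through supports, adding one element at a time.

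\subsection{Inserting an extender}

The next lemma is the main use of strict normality.

\begin{lemma}\label{insert} Suppose $s$ and $s'=s\cup\{\xi\}$ are distinct supports. Let $E=E^{s'}_\xi\in M^s_\xi$, and let
\[ i_\alpha=(k^{s'}_\alpha)^{-1}\circ k^s_\alpha:M^s_\alpha\to M^{s'}_\alpha. \]
Let $D$ be the set of $\alpha$ for which $i_\alpha$ is not the identity map of $M^s_\alpha$ onto itself.
\begin{enumerate}
\item If $\alpha\in D$, then $M^{s'}_\alpha=\Ult(M^s_\alpha,E)$ and $i_\alpha$ is the ultrapower map.
\item If $\alpha\in D$, then $[\alpha]_s$ is joined to $[\xi]_s$ by a path of edges $\zeta\in s$ with $\sigma(E)<\lambda^s_\zeta$.
\item $\xi\notin D$ and $\xi+1\in D$. For $\zeta\in s$, we have $\zeta\in D$ iff $\zeta+1\in D$, and in that case $\sigma(E)\leq\nu^s_\zeta<\lambda^s_\zeta$.
\end{enumerate}
\end{lemma}
\begin{proof} Let $\sigma=\sigma(E)$. We argue by induction on $\alpha$, and also show that
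\begin{equation}\label{inv} k^s_\alpha[\sigma]\subseteq\nu_\alpha\quad\text{for }\alpha\in D. \end{equation}
No $\alpha\leq\xi$ is in $D$. For $\alpha=\xi+1$, clauses 1 and 2 hold by the definition of a support, and \eqref{inv} holds since $j_{\xi^*,\xi+1}[\sigma_\xi]\subseteq\lambda_\xi$. If $\alpha$ is not a node of $s'$, then $i_\alpha=i_{[\alpha]_{s'}}$, and we use the induction hypothesis and \eqref{nu}.

It remains to consider $\alpha=\zeta+1$, where $\xi<\zeta\in s$. Let $F=E^s_\zeta$. Let $j:M^s_{\zeta^*}\to M^s_\alpha$ and $j':M^{s'}_{\zeta^*}\to M^{s'}_\alpha$ be the ultrapower maps by $F$ and $i_\zeta(F)$. The maps $i_\zeta$ and $i_{\zeta^*}$ agree on $V_{\sigma(F)+1}$, and $i_\alpha$ is their shift map.

If $\zeta^*\in D$, then \eqref{inv} and $\nu_{\zeta^*}\leq\sigma_\zeta$ give $\sigma\leq\sigma(F)$. So $i_\zeta$ moves $\cp(E)$, and $\zeta\in D$. It follows that if $\zeta\notin D$, then $i_\zeta$, $i_{\zeta^*}$ and $i_\alpha$ are all the identity.

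Now suppose $\zeta\in D$. By \eqref{inv}, $\sigma\leq\nu^s_\zeta<\lambda(F)$. This gives clause 2 and \eqref{inv} at $\alpha$. It also shows that $i_\alpha$ agrees with $i_\zeta$ on $V_{\sigma+1}$, so that $E$ is derived from $i_\alpha$. For clause 1 we must therefore write an arbitrary element $j'(f')(a')$ of $M^{s'}_\alpha$ as $i_\alpha(g)(u)$ with $u\in S(E)$.

Write $a'=i_\zeta(a)(u)$, where $a:V_\sigma\to V_{\lambda(F)}$ and $u\in S(E)$. Since $\lambda(F)$ is inaccessible, $a\in V_{\lambda(F)}\subseteq M^s_\alpha$. If $\zeta^*\notin D$, then $g(v)=j(f')(a(v))$ works. If $\zeta^*\in D$, write $f'=i_{\zeta^*}(f)(u)$, using pairing to get the same $u$, and put
\[ g(v)=j(f)(j(v))(a(v))\qquad(v\in V_\sigma). \]
As $\sigma\leq\sigma(F)$, Lemma \ref{closed} gives $j\rest V_\sigma\in V_{\lambda(F)}$. So $g\in M^s_\alpha$. Moreover $j\rest V_\sigma$ is defined from $F$ and $\sigma$, so $i_\alpha(j\rest V_\sigma)=j'\rest V_{i_\zeta(\sigma)}$. Hence
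\[ i_\alpha(g)(u)=j'(i_{\zeta^*}(f))(j'(u))(a')=j'(f')(a').\qedhere \]
\end{proof}

\subsection{Realizations}\label{real}

Fix supports $\emptyset=s_0\subseteq s_1\subseteq\cdots$, each obtained from its predecessor by adding one element. We write $n$ for $s_n$ in superscripts and in $[\alpha]_n$. Fix a countable $X\prec V_\Theta$ containing $\T$, $\Omega$ and this sequence, and use bars for its collapse.

An \textit{$n$-realization} $\Psi$ now assigns to each node $p$ of $s_n$ an elementary map $\psi_p:K_p\to N_p$. Here $N_p$ is transitive, and $K_p$ is the collapse of $(H_r)^{M^n_p}$ for some $r\in X$ that may depend on $p$. An arbitrary index $\alpha$ in a subscript stands for $[\alpha]_n$. We require that for each $\zeta\in s_n$,
\begin{center} $\psi_\zeta$ and $\psi_{\zeta+1}$ agree on $V_{\bar\lambda^n_\zeta}$. \end{center}
Put
\[ \eta_\zeta(\Psi)=\sup\psi_\zeta[\bar\lambda^n_\zeta],\qquad \lambda_\zeta(\Psi)=\psi_{\zeta+1}(\bar\lambda^n_\zeta). \]
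Then $N_\zeta$ and $N_{\zeta+1}$ have the same $V_{\eta_\zeta(\Psi)}$. A \textit{morphism} $\Psi\to\Psi'$ consists of elementary maps $\tau_p:N_p\to N'_p$ such that $\tau_p\circ\psi_p=\psi'_p$, and $\tau_\zeta,\tau_{\zeta+1}$ agree on $V_{\eta_\zeta(\Psi)}$ for each $\zeta\in s_n$. From \eqref{incr} we get:
\begin{enumerate}
\item[(C)] If $s_n$ is connected and $\zeta\in s_n$, then the models at all nodes $\geq\zeta+1$ have the same $V_{\lambda_\zeta(\Psi)+1}$. The components of a morphism at these nodes agree on it.
\end{enumerate}

The \textit{run} of $\Psi$ is defined by copying Lemma \ref{insert}. Let $\xi,E,D$ describe the passage from $s_n$ to $s_{n+1}$, and let $p$ be a node of $s_{n+1}$. If $p\notin D$, keep the model and the map at $[p]_n$. If $p\in D$, take the ultrapower of that model by $\psi_\xi(\bar E)$, and take the shift map. Clause 2 of Lemma \ref{insert} shows that the shift lemma applies. It applies in the same way to morphisms. The resulting identity or ultrapower maps between successive stages, and their compositions, are the \textit{step maps}. In our applications the ultrapowers will be wellfounded.

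Say that the edge $\zeta$ is \textit{packed} in $\Psi$ if $N_\zeta$ belongs to the $V_{\lambda_\zeta(\Psi)}$ of $N_{\zeta+1}$ and is closed in $N_{\zeta+1}$ under sequences indexed by $V_{\eta_\zeta(\Psi)}$.

\begin{lemma}\label{run} Each stage of the run is a realization, and morphisms extend to runs. Moreover:
\begin{enumerate}
\item Suppose the edge $\zeta$ is added during the run. Then at every stage $\Psi'$ from that point on, the models at $\zeta$ and $\zeta+1$ have the same $V_{\lambda_\zeta(\Psi')}$, and $\psi'_\zeta(\bar\lambda_\zeta)=\lambda_\zeta(\Psi')$. The two components of an extended morphism agree on $V_{\lambda_\zeta(\Psi')}\cup\{\lambda_\zeta(\Psi')\}$.
\item A packed edge $\zeta$ stays packed. If $i$ is the step map at $\zeta+1$, then the model at $\zeta$ becomes $i(N_\zeta)$, and its step map is $i\rest N_\zeta$.
\end{enumerate}
\end{lemma}
\begin{proof} At the edge being added, everything follows from the shift lemma. At any other edge $\zeta$, Lemma \ref{insert} shows that either both ends are unchanged, or the same extender is applied to both and its space is below $\eta_\zeta(\Psi)$.

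In the second case, suppose two models agree below a limit ordinal $\eta$ above the space. Then their ultrapower maps $i$ agree on $V_\eta$, and each element of rank below $\sup i[\eta]$ has the form $i(f)(a)$ with $f\in V_\eta$. So maps that agree on $V_\eta$ have shift maps that agree on $V_{\sup i[\eta]}$. If $\eta$ is inaccessible, then $\sup i[\eta]=i(\eta)$. Apply this with $\eta=\bar\lambda^n_\zeta$, with $\eta=\eta_\zeta(\Psi)$, and, for clause 1, with $\eta=\lambda_\zeta(\Psi)$.

For clause 2, note that $N_\zeta$ and $N_{\zeta+1}$ have the same functions from the domain $V_\sigma$ of the extender into $N_\zeta$. The rest follows from the elementarity of $i$.
\end{proof}

\section{On the iterability of $V$}

We now prove the three clauses of the Main Theorem in order.

\subsection{Uniqueness of branches}

Let $b\neq c$ be cofinal branches of $\T$, with $c$ wellfounded. We show that $b$ is illfounded. Since branches are closed, $\lh(\T)$ has cofinality $\omega$. By Lemma \ref{supports} we can choose the $s_n$ so that their nodes include cofinally many elements of $c$, and infinitely many $s_n$ are connected with last node in $b\setminus c$. Call these $n$ \textit{good}.

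Let $H^n_p=(H_0)^{M^n_p}$. In this subsection all domains $K_p$ are the collapses of these models. The restrictions $\pi^n_p:K_p\to H^n_p$ of the uncollapse map form a realization $\Pi^n$. By Lemma \ref{insert}, the run of $\Pi^n$ is $\la\Pi^m\mid m\geq n\ra$.

Let $[c]_m$ be the largest node of $s_m$ in $c$. Suppose $\Psi$ has a morphism into $\Pi^n$. Then the direct limit of the models at the nodes $[c]_m$ in its run embeds into $M_c$. Let $h(\Psi)$ be its height. As in Section 2, $h$ is absolute: after the nodes are renamed by integers, its only parameter is hereditarily countable. Fact (R2) holds with $[c]_n$ in place of $\ell$, and (R3) holds with the same proof.

We choose one universal hull for each edge. Write $\eta^n_\zeta=\eta_\zeta(\Pi^n)$. By countable closure, $\eta^n_\zeta<\lambda^n_\zeta$. Suppose $\zeta$ first appears in $s_m$. In $M^m_\zeta$, let $x^m_\zeta=\pi^m_\zeta$ and choose
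\[ \tau^m_\zeta:N^m_\zeta\to H^m_\zeta\quad\text{universal over}\quad V_{\eta^m_\zeta}\cup\{x^m_\zeta\}. \]
For $n>m$, let $\tau^n_\zeta,N^n_\zeta,x^n_\zeta$ be the images of these objects under the step map $i:M^m_\zeta\to M^n_\zeta$. Since $\eta^m_\zeta$ has cofinality $\omega$, we have $i(\eta^m_\zeta)=\eta^n_\zeta$. So in $M^n_\zeta$, the map $\tau^n_\zeta$ is universal over
\[ A^n_\zeta=V_{\eta^n_\zeta}\cup\{x^n_\zeta\}. \]
By clause 3 of Lemma \ref{insert}, the seeds of any extender applied at $\zeta$ lie below the image of $\lambda_\zeta$. Therefore:
\begin{enumerate}
\item[(G)] If $\zeta\in s_n$ and $n\leq n'$, then every element of $\bar H^{n'}_\zeta$ has the form $\bar\imath(f)(a)$, where $\bar\imath$ is the collapsed step map, $f\in\bar H^n_\zeta$ and $a\in V_{\bar\lambda^{n'}_\zeta}$.
\end{enumerate}
In particular, every value of $\pi^n_\zeta$ is definable in $H^n_\zeta$ from members of $A^n_\zeta$.

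For good $n$, with last node $\beta$, let $\Psi^n$ consist of $\pi^n_\beta$ and the maps
\[ \psi^n_\zeta=(\tau^n_\zeta)^{-1}\circ\pi^n_\zeta:\bar H^n_\zeta\to N^n_\zeta\qquad(\zeta\in s_n). \]
Each $\tau^n_\zeta$ is the identity on $V_{\eta^n_\zeta}$, and by \eqref{incr} this set includes $V_{\lambda^n_{\zeta'}+1}$ for all earlier edges $\zeta'$. It follows that $\Psi^n$ is a realization, that the $\tau^n_\zeta$ and the identity form a morphism $\Psi^n\to\Pi^n$, and that every edge of $\Psi^n$ is packed. By (C) and countable closure, $\Psi^n_-\in H^n_\beta$.

\begin{lemma}[Key Lemma]\label{key} Let $n<n'$ be good, with last nodes $\beta$ and $\beta'$, and suppose $[c]_{n'}>\beta$. Then
\[ k^{n'}_{\beta'}\big(h(\Psi^{n'})\big)<j_{\beta,\beta'}\big(k^n_\beta(h(\Psi^n))\big). \]
\end{lemma}
\begin{proof} Call the edges in $s_n$ \textit{old} and those in $s_{n'}\setminus s_n$ \textit{new}. For each old $\zeta$, choose in $M^n_\zeta$ an elementary submodel of $H^n_\zeta$ that includes $A^n_\zeta$ and has the same size as $A^n_\zeta$. Collapse these submodels and keep all of $H^n_\beta$ at the last node. This gives an $n$-realization $Y$ and a morphism $\iota:Y\to\Pi^n$. Universality gives a morphism $\eps:Y\to\Psi^n$. Both $\iota_\zeta$ and $\eps_\zeta$ are the identity on $V_{\eta^n_\zeta}$, and $\iota_\beta$ and $\eps_\beta$ are the identity.

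From now on $\iota$ and $\eps$ denote the extensions to stage $n'$. By (R3) we can choose the submodels so that
\[ \Psi^{n'}_-,\ \pi^{n'}_{\beta'}\in\ran\iota_{\beta'},\qquad \tau^{n'}_\zeta\in\ran\iota_\zeta\ \text{ for all new }\zeta. \]
Let $R$, with maps $\rho_p:\bar H^{n'}_p\to R_p$, be stage $n'$ of the run of $\Psi^n$. Let $\varphi_p=\eps_p\circ\iota_p^{-1}$, so that $\varphi_p\circ\pi^{n'}_p=\rho_p$. Put
\[ \Phi=\varphi_{\beta'}(\Psi^{n'}_-)\cat\la\rho_{\beta'}\ra. \]

\textit{Claim.} There is a morphism $\Phi\to R$ that is bounded at every new $\zeta$.

\medskip
Both $N^{n'}_\zeta$ and $\psi^{n'}_\zeta$ have rank below $\lambda^{n'}_\zeta$. So by (C), the model and map of $\Phi$ at $\zeta$ are their images under $\varphi_{\zeta+1}$.

Suppose $\zeta$ is new. By clause 1 of Lemma \ref{run}, they are also their images under $\varphi_\zeta$. So $\varphi_\zeta(\tau^{n'}_\zeta)$ is an elementary embedding of the model of $\Phi$ at $\zeta$ into $R_\zeta$. It commutes with the realization maps and is the identity on $V_{\eta_\zeta(R)}$. It is bounded because it belongs to $R_\zeta$.

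Suppose $\zeta$ is old. We show that $\Phi$ and $R$ coincide at $\zeta$. Let $i$ and $i^R$ be the step maps at $\zeta+1$, from stage $n$ to stage $n'$, in the runs of $\Pi^n$ and $\Psi^n$. At stage $n$, both morphisms at $\zeta+1$ fix $N^n_\zeta$ and all its elements. Hence
\[ \varphi_{\zeta+1}(i(z))=i^R(z)\qquad\text{for }z\in N^n_\zeta\cup\{N^n_\zeta\}. \]
Now $N^{n'}_\zeta=i(N^n_\zeta)$, while $R_\zeta=i^R(N^n_\zeta)$ by clause 2 of Lemma \ref{run}. So the models coincide. As for the maps, take $\bar\imath(f)(a)$ as in (G). Its image under $\psi^{n'}_\zeta$ is $i(\psi^n_\zeta(f))(\pi^{n'}_\zeta(a))$, and $\varphi_{\zeta+1}$ sends this to
\[ i^R(\psi^n_\zeta(f))(\rho_\zeta(a))=\rho_\zeta(\bar\imath(f)(a)). \]

Use $\varphi_\zeta(\tau^{n'}_\zeta)$ at new $\zeta$ and the identity elsewhere. By \eqref{incr}, the maps at the two ends of any edge $\zeta$ are both the identity on $V_{\eta_\zeta(R)}$. This proves the claim.

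\medskip
Let $\Xi$ be $\iota_{\beta'}^{-1}(\Psi^{n'}_-)$ followed by the last term of stage $n'$ of the run of $Y$. The restrictions of $\eps_{\beta'}$ form a morphism $\Xi\to\Phi$. Since $\beta<[c]_{n'}<\beta'$, the node $[c]_{n'}$ is $[\zeta]_{n'}$ for a new $\zeta$. So the claim and (R2) give
\[ h(\Xi)<h(R)=h(\Psi^n). \]

Since $[\beta']_n=\beta$, the last model of $\Xi$ is obtained from $H^n_\beta$ by finitely many ultrapowers. Apply the same extenders to $M^n_\beta$, obtaining $i':M^n_\beta\to M'$. By the shift lemma and Lemma \ref{insert}, $\iota_{\beta'}$ extends to an elementary $\iota^+:M'\to M^{n'}_{\beta'}$ such that
\[ k^{n'}_{\beta'}\circ\iota^+\circ i'=j_{\beta,\beta'}\circ k^n_\beta. \]
As $\iota^+(\Xi)=\Psi^{n'}$, we get $h(\Psi^{n'})=\iota^+(h(\Xi))<\iota^+(i'(h(\Psi^n)))$. Now apply $k^{n'}_{\beta'}$.
\end{proof}

Applying the Key Lemma along an infinite sequence of good stages shows that $M_b$ is illfounded. This proves clause 1 of the Main Theorem.

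\subsection{Successor steps}

Let $M_\alpha$ be the last model of $\T$, and extend $\T$ by $E_\alpha$. We may assume $\alpha>0$. Lemmas \ref{supports} and \ref{insert} hold for the extended tree, since their proofs do not use the wellfoundedness of a last model at a successor index.

Fix a support $s\ni\alpha$. The model $M^s_{\alpha+1}$ is wellfounded, because $M^s_\alpha$ is countably closed and so $E^s_\alpha$ is countably complete in $V$. By clause 3 of Lemma \ref{insert}, each insertion that affects $\alpha+1$ has its seeds below the image of $\nu^s_\alpha$. So by Lemma \ref{supports}, every element of $M_{\alpha+1}$ has the form $k^s_{\alpha+1}(g)(u)$, where $g$ has domain $V_{\nu^s_\alpha}$ and $u\in V_{\nu_\alpha}$.

Suppose the ordinals $k^s_{\alpha+1}(g_m)(u_m)$ descend, where each $g_m$ is ordinal valued. Let
\[ B_m=\{(v,w):g_m(v)>g_{m+1}(w)\}. \]
As $\nu^s_\alpha<\lambda^s_\alpha$, we have $B_m\in M^s_\alpha$ and $k^s_\alpha(B_m)=k^s_{\alpha+1}(B_m)$. Consider the tree of finite sequences $\la v_0,\dots,v_l\ra$ with $(v_m,v_{m+1})\in B_m$ for all $m<l$. It belongs to $M^s_\alpha$ and is wellfounded. Its image under $k^s_\alpha$ has the branch $\la u_m\mid m<\omega\ra$. This contradicts the wellfoundedness of $M_\alpha$, and proves clause 2.

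\subsection{Existence of branches}

Here we adapt the enlargement argument of Martin and Steel \cite{IT}. Suppose first that $\lh(\T)$ is a countable limit ordinal. Assume toward a contradiction that every cofinal branch is illfounded.

Choose connected supports $\emptyset=t_0\subseteq t_1\subseteq\cdots$ with union $\lh(\T)$. Let $U$ be the tree of height $\omega$ whose $k$th level consists of the nodes of $t_k$, where the predecessor of $p$ at level $k+1$ is $[p]_{t_k}$. Each $u=(k,p)\in U$ carries the model $M_u=M^{t_k}_p$. We have step maps $i_{u,u'}$ for $u<_Uu'$, and $i_u:V\to M_u$ from the root. Call $(k+1,p)$ \textit{old} if $p=[\zeta]_{t_{k+1}}$ for some $\zeta\in t_k$, and \textit{new} otherwise.

\begin{lemma}\label{room} There are ordinals $r_u$, for $u\in U$, such that whenever $u'$ is an immediate successor of $u$, we have $r_{u'}=i_{u,u'}(r_u)$ if $u'$ is old, and $r_{u'}<i_{u,u'}(r_u)$ if $u'$ is new.
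\end{lemma}
\begin{proof} Let $B$ be the set of branches of $U$ with infinitely many new points. Given $\la p_k\mid k<\omega\ra\in B$, let $d=\bigcup_k[0,p_k]_T$. If $d$ were $[0,\alpha]_T$ or $[0,\alpha)_T$, with $\alpha=\sup d<\lh(\T)$, then $p_k=[\alpha]_{t_k}$ for all $k$, and the points would eventually be old. So $d$ is either a cofinal branch of $\T$, or a cofinal branch of some $\T\rest\alpha$ other than $[0,\alpha)_T$. By our assumption in the first case, and by clause 1 of the Main Theorem in the second, $M_d$ is illfounded. Since the $t_k$ exhaust $\lh(\T)$, $M_d$ is the direct limit along our branch of $U$.

So for each $x\in B$ we can fix ordinals $\gamma^x_k$ and an infinite $I_x\subseteq\omega$ such that $\gamma^x_{k+1}\leq i_{x(k),x(k+1)}(\gamma^x_k)$, with strict inequality for $k\in I_x$. Consider pairs $(u,f)$, where $f$ is an ordinal valued function on the members of $B$ that pass through $u$. Put $(u',f')\prec(u,f)$ if
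\begin{enumerate}
\item $u<_Uu'$ and $u'$ is new;
\item $f'(x)\leq f(x)$ for all $x\in B$ through $u'$, with strict inequality if $I_x$ meets the interval $[\mathrm{level}(u),\mathrm{level}(u'))$.
\end{enumerate}
An infinite descending chain would determine some $x\in B$ at which the values descend infinitely often. So $\prec$ is wellfounded. Let $\mathrm{rk}$ be its rank function.

Identify $U$ with a tree on $\omega$. For $u$ at level $k$, the function $f_u:x\mapsto\gamma^x_k$ is in $M_u$ by $2^{\aleph_0}$-closure. If $u$ is new or is the root, put $r_u=i_u(\mathrm{rk})(u,f_u)$. If $u'$ is a new point above such a $u$, then $(u',f_{u'})\prec(u,i_{u,u'}(f_u))$, so $r_{u'}<i_{u,u'}(r_u)$. At old points, define $r_u$ by the required equation.
\end{proof}

Refine the $t_k$ to a sequence of supports as in Section \ref{real}, and put $\la r_u\mid u\in U\ra$ into $X$. We build a realization for each $t_k$ such that
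\begin{enumerate}
\item the domain $K_u$ at $u$ is the collapse of $(H_{r_u})^{M_u}$;
\item all models are closed under $\omega$-sequences, and all edges are packed;
\item the last models $P_k$ satisfy $P_{k+1}\in P_k$.
\end{enumerate}
The third item is the desired contradiction. For $k=0$, use the uncollapse map.

Suppose we have the realization for $t_k$. Run it to $t_{k+1}$, obtaining maps $\rho_u$ into models $R_u$. At each step an extender from a countably closed model is applied to a countably closed model. So all models of the run are wellfounded and countably closed.

Let $\Omega'$ be the image of $\bar\Omega$ in $P_k$. Since the edges are packed, (C) shows that all the initial models except $P_k$ lie in $V^{P_k}_{\Omega'}$. By induction along the run, each model is either an element of $V^{P_k}_{\Omega'}$ or a definable class of $P_k$ in which the image of $\bar\Omega$ is $\Omega'$. Indeed, every extender used then lies in $V^{P_k}_{\Omega'}$, so $P_k$ can form the next ultrapowers. In particular each $R_u\subseteq P_k$.

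Leave the old points unchanged. If $u$ is new, then by Lemma \ref{room}, $K_u$ is an element of the domain of $\rho_u$. Restrict $\rho_u$ to an elementary map $K_u\to\rho_u(K_u)$. The last node is new, and there we put $P_{k+1}=\rho_u(K_u)\in P_k$.

Every other new $u$ is $[\zeta]_{t_{k+1}}$ for an edge $\zeta$ added during the run. Let $\eta$ and $\lambda$ be the values of $\eta_\zeta$ and $\lambda_\zeta$ in the run. By clause 1 of Lemma \ref{run} and countable closure, $\eta<\lambda$ and $\lambda$ is inaccessible in $R_u$. Inside $R_u$, take an elementary submodel of $\rho_u(K_u)$ of size less than $\lambda$ that includes $V_\eta\cup\rho_u[K_u]$ and is closed under $|V_\eta|$-sequences. Replace the model at $u$ by the collapse of this submodel. The collapse lies in $V_\lambda$, which is shared with the model at $\zeta+1$. So $\zeta$ is now packed.

The edges in $t_k$ remain packed by clause 2 of Lemma \ref{run}. By \eqref{incr}, the replacement made at one edge does not disturb the earlier edges. This completes the construction, and proves clause 3 for countable trees.

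Now let $\lh(\T)$ be any limit ordinal below the least measurable cardinal, and let $g$ be generic for $\mathrm{Coll}(\omega,\lh(\T))$. This forcing is smaller than every critical point in $\T$. So by the L\'evy--Solovay argument, $\T$ lifts to a strictly normal tree on $V[g]$, with models $M_\alpha[g]$ and the same maps on the ordinals. That tree is countable, so it has exactly one cofinal wellfounded branch in $V[g]$. By homogeneity this branch is in $V$. The proof of the Main Theorem is complete.

\begin{proof}[Proof of Corollary \ref{cor}] Copy a strictly normal tree $\bar\T$ on the given model to a tree $\T$ on $V$, with copy maps $\pi_\alpha$. It is enough to see that $\T$ is strictly normal, for then the Main Theorem supplies the branches and the wellfoundedness. This follows from $\nu_\alpha\leq\pi_\alpha(\bar\nu_\alpha)$, which we check by induction. At successors equality holds. At a limit $\alpha$, for all large $\beta<_T\alpha$ we have $\bar\nu_\alpha=\bar\jmath_{\beta,\alpha}(\nu')$ for some $\nu'\geq\bar\nu_\beta$. Hence $\pi_\alpha(\bar\nu_\alpha)=j_{\beta,\alpha}(\pi_\beta(\nu'))\geq j_{\beta,\alpha}(\nu_\beta)$.
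\end{proof}

\section{On the failure of UBH for closed extenders}

In this section we prove Theorem \ref{counter}. The idea of placing an alternating chain over an ultrapower that is not countably closed is due to Woodin. The chain of Lemma \ref{chain} is modeled on that of Neeman and Steel \cite{NS}. We obtain the ultrapower from an extender that is strongly closed in its own model, and we use extendibility to move the chain above that extender.

\subsection{The first $\omega+1$ extenders}

Fix a strong cardinal $\kappa$ with $\gamma<\kappa<\mu$. Let $\delta$ be the least Woodin cardinal above $\mu$ that is the critical point of a short strongly closed extender. It exists because $\mu$ has these two properties and is extendible. Extendibility also gives
\begin{enumerate}
\item[$(*)_\delta$] $\delta$ is inaccessible, and there are an inaccessible $\delta'$ and an elementary $i:V_\delta\to V_{\delta'}$ with $i(\mu)>\delta$.
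\end{enumerate}
Take a sufficiently strong $j:V\to N$ with critical point $\kappa$, and let $G$ be the short extender of length $\delta$ derived from $j$. The factor map $\Ult(V,G)\to N$ is the identity on $V_\delta$. Its range contains $\delta$, which is definable from $\mu$, so it fixes $\delta$. Hence $(*)_\delta$ holds in the $V_{j_G(\kappa)}$ of $\Ult(V,G)$.

We code $G$ as the subset $\{(a,A):a\in G(A)\}$ of $V_\delta$. We write $G_a=\{A:a\in G(A)\}$, which belongs to $V_{\kappa+2}$.

The first $\omega$ steps of $\T$ are the linear iteration of a short strongly closed extender with critical point $\delta$. Let
\[ W=M_\omega,\qquad\lambda=j_{0,\omega}(\delta),\qquad F=j_{0,\omega}(G). \]
Then $\lambda=\sup_n\lambda_n$ has cofinality $\omega$ in $V$ and is Woodin in $W$. The extender $F$ is strongly closed in $W$, with critical point $\kappa$ and length $\lambda$. Put $E_\omega=F$. Normality requires us to apply it to $V$, so
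\[ M:=M_{\omega+1}=\Ult(V,F). \]
This model agrees with $\Ult(W,F)$ through $j_F(\kappa)+1$, and the two have the same $j_F(\kappa^+)$. Illfoundedness of $M$ would appear below $j_F(\kappa^+)$, so $M$ is wellfounded. Moreover $V^M_\lambda=V^W_\lambda$, and $M$ satisfies $(*)_\lambda$.

\subsection{A chain below $\lambda$}

An \textit{alternating chain} has $0^*=0$ and $n^*=n-1$ for $n>0$. Its cofinal branches are $\ev=\{0,2,4,\dots\}$ and $\od=\{0,1,3,\dots\}$. Let $Q=(V^W_\lambda,\in,F)$.

\begin{lemma}\label{chain} In $V$ there is a normal alternating chain $\U$ on $W$, with short extenders and critical points $\mu<\kappa_0<\kappa_1<\cdots$, such that:
\begin{enumerate}
\item each $\U\rest n$ belongs to $V^W_\lambda$;
\item the direct limits of $Q$ along the two branches are the same transitive structure $Q_\infty$;
\item $j_\ev(\kappa_0)<j_\od(\kappa_0)$ and $j_\od(\kappa_1)<j_\ev(\kappa_1)$.
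\end{enumerate}
\end{lemma}
\begin{proof} We use the one-step construction of \cite{PD}. In this proof $W_n$, $E_n$, $\lambda_n$ and $j_{m,n}$ refer to $\U$. Each finite stage is internal to $W$, so its maps fix $\lambda$. For $\theta\geq1$, let $t_n(\theta)\subseteq V_\lambda^{W_n}$ be the theory of $V^{W_n}_{\lambda+\omega\cdot\theta}$ with constants for $\lambda$, $j_{0,n}(F)$ and the members of $V^{W_n}_\lambda$. Say that $\kappa'$ is \textit{$\theta$-reflecting} in $W_n$ if it is ${<}\lambda$-strong there with respect to $t_n(\theta)$. Since $\lambda$ is Woodin, such cardinals are unbounded in $\lambda$.

At stage $n$ we have $\kappa_n,\theta,\theta'$ such that $\kappa_n$ is $\theta$-reflecting in $W_n$ and
\[ t_n(\theta)\cap V_{\kappa_n}=t_{n^*}(\theta')\cap V_{\kappa_n}. \]
Given $1\leq\xi<\theta$, choose $\kappa_{n+1}<\lambda$ that is $\xi$-reflecting in $W_n$, as large as we please. Then choose in $W_n$ a short strongly closed $E_n$, with critical point $\kappa_n$ and length $\lambda_n\in(\kappa_{n+1},\lambda)$, that preserves $t_n(\theta)$ below $\lambda_n$. With $\theta''=j_{n^*,n+1}(\theta')$ we get
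\[ t_{n+1}(\theta'')\cap V_{\lambda_n}=t_n(\theta)\cap V_{\lambda_n}. \]
This common theory has constants for $\kappa_{n+1}$ and $t_n(\xi)\cap V_{\kappa_{n+1}}$. So there is $\xi'$ with $1\leq\xi'<\theta''$ such that $\kappa_{n+1}$ is $\xi'$-reflecting in $W_{n+1}$ and
\[ t_{n+1}(\xi')\cap V_{\kappa_{n+1}}=t_n(\xi)\cap V_{\kappa_{n+1}}. \]
If $\theta=\xi+1$, we can and do take $\theta''=\xi'+1$. We are now at stage $n+1$, with the pair $\xi',\xi$.

To continue forever, fix $\theta_0\geq1$ and $\theta_1>\theta_0+1$ with $t_0(\theta_0)=t_0(\theta_1)$. Start with $\theta=\theta'=\theta_1$ and $\kappa_0>\mu$. At an even stage $n$ we have $\theta=j_{0,n}(\theta_1)$, and we choose $\xi=j_{0,n}(\theta_0)+1$. At the next stage $\theta$ is then a successor greater than $1$, and we choose its predecessor. This yields $\xi'=j_{0,n+2}(\theta_0)$. We replace it by $j_{0,n+2}(\theta_1)$, which has the same theory.

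Fix in $V$ an increasing sequence $\la\zeta_n\mid n<\omega\ra$ cofinal in $\lambda$. Choose $\kappa_{n+1}$ above $\kappa_n$, above all earlier lengths, and above $j_{m,n}(\zeta_n)$ for all $m\leq_Un$. Then $\U$ is normal. Along either branch, every element of $V^{W_m}_\lambda$ is eventually mapped below the critical point. So both direct limits equal the union of the structures $j_{0,n}(Q)$ cut at $\kappa_{n+1}$; these cohere because the theories agree.

Finally, choose $\kappa_2>j_{0,1}(\kappa_1)$. Then $j_\od(\kappa_1)<\kappa_2<\lambda_1\leq j_\ev(\kappa_1)$. Also $j_\ev(\kappa_0)=\kappa_0<j_\od(\kappa_0)$.
\end{proof}

Let $X$ be a countable elementary submodel of a large $V_\Theta$ containing $Q$, $\U$ and $\mu$. Use bars for the collapse, and let $\pi:\bar Q\to Q$ be the uncollapse map. Call an elementary $e:\bar Q\to(V_\delta,\in,G)$ \textit{faithful} if it agrees with $\pi$ on $V^{\bar Q}_{\bar\mu+1}$. For faithful $e$ we have
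\begin{equation}\label{colors} G_{e(a)}=e(\bar F_a)=\pi(\bar F_a)=F_{\pi(a)}\qquad(a\in\bar Q). \end{equation}
Also, $e\bar\U=\bigcup_ne(\bar\U\rest n)$ is a normal alternating chain on $V$.

\begin{lemma}\label{both} For each $d\in\{\ev,\od\}$ there is a faithful $e$ such that $d$ is a wellfounded branch of $e\bar\U$.
\end{lemma}
\begin{proof} The map $\pi\rest V^{\bar Q}_{\bar\mu+1}$ lies in $V_\delta$, so it is fixed by the iteration map $V\to W$. By absoluteness, $W$ contains an elementary embedding $\bar Q\to Q$ extending it. Pulling this statement back to $V$, we see that faithful maps exist.

Let $d'$ be the other branch. By Lemma \ref{chain}, fix an ordinal $a\in\bar Q$ with $\bar\jmath_d(a)<\bar\jmath_{d'}(a)$. Choose a faithful $e$ with $e(a)$ least. By the Main Theorem, $e\bar\U$ has a cofinal wellfounded branch. Suppose it is $d'$, with branch embedding $j':V\to N'$.

The finite iterates of $\bar Q$ are definable over $\bar Q$, and $e$ restricts to a commuting system of elementary maps on them. In the limit we get an elementary $g:\bar Q_\infty\to j'(V_\delta,\in,G)$ with $g\circ\bar\jmath_{d'}=j'(e)$. By absoluteness there is such a map in $N'$. So in $V$ there is an elementary $g:\bar Q_\infty\to(V_\delta,\in,G)$ with $g\circ\bar\jmath_{d'}=e$. Then $g\circ\bar\jmath_d$ is faithful and sends $a$ below $e(a)$, a contradiction.
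\end{proof}

\subsection{The two branches}

Let $i:V^M_\lambda\to V^M_{\lambda'}$ witness $(*)_\lambda$ in $M$, and put
\[ \U^*=\bigcup_ni(\U\rest n). \]
This is a normal alternating chain on $M$ with short extenders. Its critical points lie above $i(\mu)>\lambda$. Let $\T$ consist of the first $\omega+1$ extenders followed by $\U^*$. Then $\T$ is normal and non-overlapping, and has length $\omega\cdot2$. The only failure of strict normality is that $\nu_\omega=\lambda_\omega$.

\begin{lemma} Both cofinal branches of $\T$ are wellfounded.
\end{lemma}
\begin{proof} Suppose the branch $d$ of $\U^*$ is illfounded, as witnessed by ordinals $\alpha_n$ in models along $d$. Choose $X$ above so that $\ran\pi$ contains seeds representing $i$ and all the $\alpha_n$ in $M=\Ult(V,F)$. Let $e$ be given by Lemma \ref{both} for $d$. By \eqref{colors},
\[ k\big(j_F(f)(\pi(a))\big)=j_G(f)(e(a)) \]
defines an elementary embedding $k$ from an elementary submodel of $M$ into $\Ult(V,G)$. Its domain contains $i$ and the $\alpha_n$, and $k(\U\rest n)=e(\bar\U\rest n)$.

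The model $\Ult(V,G)$ contains $V_\delta$ and is countably closed, and $k(\lambda)$ is inaccessible there. So $e\bar\U$ belongs to the domain of $k(i)$. The ordinals $k(\alpha_n)$ witness that $d$ is illfounded in the chain
\[ \bigcup_nk(\U^*\rest n)=k(i)(e\bar\U) \]
on $\Ult(V,G)$. Illfoundedness of a branch is witnessed below any inaccessible above the tree. So by the elementarity of $k(i)$, the branch $d$ of $e\bar\U$ is illfounded over $\Ult(V,G)$. It is then illfounded over $V_\delta$, and hence over $V$. This contradicts the choice of $e$.
\end{proof}

It remains to prove the last sentence of Theorem \ref{counter}. In \cite{ST}, a normal tree is called \textit{tame} if each $M_{\alpha^*}$ has, below $\cp(E_\alpha)$, a strong cardinal that reflects strong cardinals and a larger strong cardinal. For $\gamma<\mu$, the existence of our tree with critical points above $\gamma$ is a $\Sigma_2$ statement, so it holds in $V_\mu$. Since $\mu$ is Woodin, $V_\mu$ has a proper class of strong cardinals that reflect strong cardinals. If $\gamma$ lies above two of them, the resulting tree is tame in $V_\mu$. \qed

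\begin{thebibliography}{99}
\bibitem{AS} A. Andretta and J. R. Steel, \textit{How to win some simple iteration games}, Ann. Pure Appl. Logic 83 (1997); arXiv:math/9310212.
\bibitem{PD} D. A. Martin and J. R. Steel, \textit{A proof of projective determinacy}, J. Amer. Math. Soc. 2 (1989), 71--125.
\bibitem{IT} D. A. Martin and J. R. Steel, \textit{Iteration trees}, J. Amer. Math. Soc. 7 (1994), 1--73.
\bibitem{Mit} W. J. Mitchell, \textit{Embeddings of iteration trees}, arXiv:math/9204209.
\bibitem{FSIT} W. J. Mitchell and J. R. Steel, \textit{Fine structure and iteration trees}, Lecture Notes in Logic 3, Springer, 1994.
\bibitem{Nee} I. Neeman, \textit{Inner models in the region of a Woodin limit of Woodin cardinals}, Ann. Pure Appl. Logic 116 (2002), 67--155.
\bibitem{NS} I. Neeman and J. R. Steel, \textit{Counterexamples to the unique and cofinal branches hypotheses}, J. Symbolic Logic 71 (2006), 977--988.
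\bibitem{ST} G. Sargsyan and N. Trang, \textit{Non-tame mice from tame failures of the unique branch hypothesis}, arXiv:1211.0761.
\bibitem{ST2} G. Sargsyan and N. Trang, \textit{Tame failures of the unique branch hypothesis and models of $AD_{\mathbb R}+\Theta$ is regular}, J. Math. Log. 16 (2016).
\bibitem{Sch} F. Schlutzenberg, \textit{Measures in mice}, arXiv:1301.4702.
\bibitem{St02} J. R. Steel, \textit{Core models with more Woodin cardinals}, J. Symbolic Logic 67 (2002), 1197--1226.
\bibitem{St22} J. R. Steel, \textit{A comparison process for mouse pairs}, Lecture Notes in Logic, Cambridge University Press, 2022.
\bibitem{SEM} W. H. Woodin, \textit{Suitable extender models I}, J. Math. Log. 10 (2010), 101--339.
\end{thebibliography}
\end{document}
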